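\documentclass[journal,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ED}{\mathrm{ED}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\lceil#1\rceil}
\newcommand{\floor}[1]{\lfloor#1\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Near-Singleton Insertion--Deletion Codes\\ with Order-Optimal Symbol Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A code of length $n$ that corrects $\delta n$ adversarial insertions and deletions has asymptotic rate at most $1-\delta$. Synchronization strings give efficient codes within $\eps$ of this limit, using symbols of $O(\eps^{-1}\log\eps^{-1})$ bits, while exponential-time greedy codes need only $O(\eps^{-1})$ bits.
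This paper closes that gap. We adapt the successive revelation method of Xu and Wang by splitting every symbol into tracks of doubling width and using each decoded track as the synchronization string for the next.
For every $\delta\in(0,1)$ and $\eps\leq\frac12\min\{\delta,1-\delta\}$, we obtain rate $1-\delta-\eps$ with deterministic polynomial-time encoding and decoding and symbols of $O(H(\delta)/\eps)$ bits, where $H$ is the binary entropy. This symbol length is optimal up to an absolute constant. As $\delta\to1$, the rate loss also has the same leading constant as the greedy bound.
\end{abstract}

\section{Introduction}

In the adversarial insertion--deletion channel, a word of length $n$ over an alphabet of size $q$ undergoes at most $\delta n$ insertions and deletions, chosen with full knowledge of the word. The receiver is not told where they occurred. The adversary may simply delete a suffix, so the asymptotic rate of a code cannot exceed the Singleton bound $1-\delta$. We ask how long the symbols must be for an efficient code to come within $\eps$ of this bound.

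Without a complexity constraint, Levenshtein's greedy argument~\cite{lev} shows that
\[
  \log q=O\bigl(H(\delta)/\eps\bigr)
\]
suffices, and packing bounds~\cite{kk,hss} show that this order is necessary. The first efficient codes approaching the Singleton bound are due to Haeupler and Shahrasbi~\cite{hs}. They attach one symbol of a fixed \textit{synchronization string} to each symbol of a Hamming-metric code. With algebraic-geometry codes, their construction gives
\[
  \log q=O\bigl(\eps^{-1}\log\eps^{-1}\bigr).
\]
To our knowledge, this has remained the best bound for efficient codes at fixed $\delta$. The extra logarithm is built into the method. A synchronization string of accuracy $\eps$ needs $\Omega(\log\eps^{-1})$ bits per position~\cite{chlsw}. These bits carry no data, so the payload must be longer by a factor of order $1/\eps$.

This paper removes the logarithm using \textit{successive revelation}, which Xu and Wang~\cite{xw} introduced for the stochastic torn-paper channel. Their idea is that data, once decoded, can do the work of a pilot. We divide the bits of each symbol into tracks whose widths double. A narrow bootstrap track positions the received symbols coarsely, but well enough to decode the first payload track. That track is wider, so it positions them more accurately, and so on. The positioning error decays exponentially in the width. The losses of the tracks therefore form a convergent series, however large the alphabet is.

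The resulting codes have deterministic polynomial-time encoders and decoders, and they correct every admissible error pattern for every message. Their rate satisfies
\[
  R\geq1-\delta-O\left(\frac{H(\delta)}{\log q}\right)
\]
whenever $q$ is a power of four exceeding a fixed polynomial in $1/\min\{\delta,1-\delta\}$. Efficient codes thus approach the Singleton bound with the same symbol length as the best codes, up to a constant that depends on neither $\delta$ nor $\eps$.

Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:results} states the theorems. The encoder and decoder appear in Section~\ref{sec:construction}, and the proofs in Section~\ref{sec:analysis}. Section~\ref{sec:conclusion} records what remains open.

\begin{table}[t]
\centering
\caption{Bits lost per symbol, $(1-\delta-R)\log q$, for fixed $\delta$ and large $q$.}
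\label{tab:compare}
\begin{tabular}{lll}
\hline
Result & Loss & Polynomial time\\
\hline
Converse~\cite{kk,hss} & $\Omega(H(\delta))$ & \\
Greedy codes~\cite{lev} & $2H(\delta)$ & no\\
Synchronization strings~\cite{hs} & $O(\log\log q)$ & yes\\
This paper, every $\delta$ & $O(H(\delta))$ & yes\\
This paper, $\delta\to1$ & $(2+o(1))H(\delta)$ & yes\\
\hline
\end{tabular}
\end{table}

\section{Related Work}
\label{sec:related}

Under $k$ insertions and deletions, a word is confusable with at most $\binom nk^2q^k$ words of the same length. Greedy selection~\cite{lev} therefore achieves the asymptotic rate
\[
  R_{\mathrm{GV}}=1-\delta-\frac{2H(\delta)}{\log q}.
\]
Efficient codes of positive rate were first constructed by Schulman and Zuckerman~\cite{sz}. The closest predecessor of our result is~\cite{hs}. When the index length is optimized for a given alphabet, it yields
\[
  R_{\mathrm{HS}}=1-\delta-O\left(\frac{\log\log q}{\log q}\right).
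\]
Later work reduced the alphabet of the synchronization string~\cite{chlsw} and the decoding time~\cite{hrs}, but kept a fixed index. Table~\ref{tab:compare} compares these rates with ours.

Other results concern different regimes. Cheng \textit{et al.}~\cite{cjlw} and Haeupler~\cite{hae} obtained binary codes with redundancy $O(k\log^2(n/k))$ from document-exchange sketches. The $q$-ary version in~\cite{hae} has $\Theta(k+k\log^2(n/k)/\log q)$ redundant symbols, whereas approaching the Singleton bound requires the coefficient of $k$ to tend to one. For a fixed number of errors, the greedy bound has recently been matched by efficient codes~\cite{bwhv,gsy} and improved existentially~\cite{engad}. Linear codes are limited to rate $(1-\delta)/2$~\cite{cghl}, a limit that algebraic-geometry codes approach over constant-size fields~\cite{vht}.

From Xu and Wang~\cite{xw} we take the use of decoded tracks as a positional reference, and the random shift that makes data suitable for this purpose. Liu and Raviv~\cite{lr} also constructed capacity-achieving torn-paper codes. Both works treat random cuts and average error. Self-matchings and positioning by repeated longest common subsequences come from~\cite{hs}; we add a stopping argument that needs only logarithmically many repetitions. Reducing self-matchings to short windows, and appending a protected sketch to a word, follow~\cite{cjlw,hae}. Choosing a convenient representative of a coset is a classical masking technique~\cite{heegard}. Our bootstrap for small $\delta$ describes blocks by their adjacent pairs, as in~\cite{cms}, and refines an alignment by an iteration patterned on model-based compressive sensing~\cite{bcdh,bbc}.

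\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

We write $\log$ for $\log_2$, $H$ for the binary entropy function, and $[n]$ for $\{1,\ldots,n\}$. Sets are identified with their indicator vectors, so that $\oplus$ is symmetric difference. For $\delta\in(0,1)$, put
\[
  \rho\triangleq1-\delta,\qquad \theta\triangleq\min\{\delta,\rho\},
\]
and note that $H(\delta)=\Theta(\theta\log(1/\theta))$. Constants in $O(\cdot)$, $\Omega(\cdot)$, and $\Theta(\cdot)$ are absolute. The length $n$ is always sufficiently large in terms of the other fixed parameters.

\subsection{Channel Model}

A \textit{matching} between words $x$ and $y$ is a set of pairs $(i_1,j_1),\ldots,(i_t,j_t)$, strictly increasing in both coordinates, with $x_{i_a}=y_{j_a}$ for all $a$. The least number of insertions and deletions that turn $x$ into $y$ is
\begin{equation}
  \ED(x,y)=|x|+|y|-2\max_{\calM}|\calM|,
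  \label{eq:ed}
\end{equation}
where $\calM$ ranges over matchings. On input $X$ of length $n$, the channel may output any $Y$ with
\[
  \ED(X,Y)\leq k\triangleq\floor{\delta n}.
\]
A \textit{self-matching} of $x$ is a matching between $x$ and itself that contains no pair $(i,i)$. The largest size of a self-matching is denoted by $\sm(x)$.

\subsection{Codes and Error Criterion}

A \textit{$\delta$-code} maps $K$-bit messages to $q$-ary words of length $n$ so that every channel output determines the message. We allow $K=0$. The rate and the \textit{defect} of the code are
\[
  R\triangleq\frac{K}{n\log q},
  \qquad
  \Delta\triangleq(1-\delta-R)\log q.
\]
An \textit{efficient family} contains a code for every sufficiently large $n$, with uniform deterministic algorithms for construction, encoding, and decoding that run in time $n^{O(1)}$.

A \textit{partial word} is a word in which some coordinates are erased. Its \textit{score} against a word $x$ is the number of unerased coordinates at which it agrees with $x$, minus the number at which it disagrees.

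\section{Main Results}
\label{sec:results}

Each symbol is a string of $\log q$ bits, which we split into fields of widths $c_0,c_1,\ldots,c_M$. The $j$th fields of the $n$ symbols form track $j$. Track $0$, the bootstrap, is a $\delta$-code on its own. The other tracks are protected only against substitutions and erasures. The decoder uses track $j-1$ to assign positions to received symbols, and then decodes track $j$. The following property measures how well a track serves as a reference.

\begin{definition}[Locating code]
\label{def:locating}
A code of length $n$ is \textit{$\eta$-locating} if it comes with integers $0\leq\tau\leq n$ and $1\leq s\leq n$ and a number $\mu$ such that
\begin{equation}
  2\tau+2s\mu+2^{1-s}n\leq\eta n
  \label{eq:locating}
\end{equation}
and every codeword $x$ satisfies $\sm(x_1\cdots x_{n-\tau})\leq\mu$.
\end{definition}

\begin{theorem}[Adding tracks]
\label{thm:tracks}
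Suppose that there is an efficient family of $\eta$-locating $\delta$-codes with alphabet size $2^{c_0}$ and defect at most $\Delta_0$. Let $c\geq16$ be even, and let $\log q-c_0$ be an even integer that is at least $c$. Then there is an efficient family of $q$-ary $\delta$-codes with
\begin{equation}
  \Delta\leq\Delta_0+3\eta c+O\bigl(c^22^{-c/4}\bigr).
  \label{eq:tracks}
\end{equation}
\end{theorem}

The right-hand side of~\eqref{eq:tracks} does not involve $q$. The reason is that a payload track of width $w$ can be made $O(w2^{-w/4})$-locating. The next track has width $O(w)$, and so it gives up only $O(w^22^{-w/4})$ bits per symbol. Summing over $w=c,2c,4c,\ldots$ gives the last term. Two choices of bootstrap lead to the next theorem.

\begin{theorem}[Bounded defect]
\label{thm:defect}
There is an absolute constant $C$ with the following properties. Let $\delta\in(0,1)$, let $\lambda\triangleq\log(2/\rho)$, and let $q$ be a power of four.
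\begin{enumerate}
\item[(a)] If $\log q\geq C\lambda$, there is an efficient family of $q$-ary $\delta$-codes with
\[
  \Delta\leq\rho\,(2\lambda+4\log\lambda+C).
\]
This bound is $O(1)$ for all $\delta$, and it is $(2+o(1))H(\delta)$ as $\delta\to1$.
\item[(b)] If $\log q\geq C\log(1/\theta)$, there is an efficient family of $q$-ary $\delta$-codes with $\Delta\leq CH(\delta)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimal symbol length]
\label{thm:alphabet}
For all $\delta,\eps\in(0,1)$, there is an efficient family of $\delta$-codes of rate at least $1-\delta-\eps$ with $\log q=O(1/\eps)$. If $\eps\leq\theta/2$, one can take
\[
  \log q=O\bigl(H(\delta)/\eps\bigr).
\]
Conversely, if $\eps\leq\theta/2$ and $q$-ary $\delta$-codes of rate at least $1-\delta-\eps$ exist for infinitely many $n$, then $\log q=\Omega(H(\delta)/\eps)$.
\end{theorem}

The converse follows from known counting arguments~\cite{kk,hss}. We include its short proof to show that the constant is uniform in $\delta$.

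\section{The Doubling-Track Construction}
\label{sec:construction}

\subsection{Encoder}

Fix the data of Theorem~\ref{thm:tracks}. Let $M\geq1$ be the largest integer with $(2^M-1)c\leq\log q-c_0$. Set $c_j\triangleq2^{j-1}c$ for $1\leq j<M$, and give all remaining bits to track $M$. The widths $c_1,\ldots,c_M$ are even, and
\begin{equation}
  2^{j-1}c\leq c_j<3\cdot2^{j-1}c,\qquad1\leq j\leq M.
  \label{eq:widths}
\end{equation}
Put $\eta_0\triangleq\eta$ and, for $1\leq j\leq M$,
\begin{equation}
  \eta_j\triangleq19c_j2^{-c_j/4},
  \qquad
  a_j\triangleq\floor{n-k-\eta_{j-1}n}.
  \label{eq:thresholds}
\end{equation}

Let $\calC_0$ be the bootstrap code. For $j\geq1$, let $\calC_j$ be the code of Lemma~\ref{lem:payload} below, with width $c_j$ and threshold $a_j$. It is $\eta_j$-locating, and it can be decoded from any partial word of score at least $a_j$.

The encoder splits the message into $M+1$ segments and encodes segment $j$ as $X^{(j)}\in\calC_j$. It transmits the word $X$ with symbols
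\[
  X_i=\bigl(X^{(0)}_i,X^{(1)}_i,\ldots,X^{(M)}_i\bigr),\qquad i\in[n].
\]

\subsection{Decoder}

Let $Y^{(j)}$ be track $j$ of the received word. The decoder first recovers $X^{(0)}$ from $Y^{(0)}$ with the bootstrap decoder. It then runs stages $j=1,\ldots,M$. At stage $j$, let $\tau$ and $s$ be the parameters of $\calC_{j-1}$ in Definition~\ref{def:locating}. The \textit{reference} is the prefix of $X^{(j-1)}$ of length $n-\tau$.

For $h=1,\ldots,s$, the decoder computes a largest matching $\calM_h$ between the reference and $Y^{(j-1)}$ that avoids the received positions used by $\calM_1,\ldots,\calM_{h-1}$.

For each $h=0,\ldots,s$, it then forms a partial word $w^{(h)}$ of length $n$. If $\calM_1\cup\cdots\cup\calM_h$ contains exactly one pair $(i,i')$ with first coordinate $i$, then
\[
  w^{(h)}_i\triangleq Y^{(j)}_{i'}.
\]
Otherwise, coordinate $i$ is erased. The decoder of $\calC_j$ is applied to $w^{(h)}$, and any message it returns is encoded again to give a candidate $\widehat X\in\calC_j$. The candidate is accepted as track $j$ if
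\begin{equation}
  \ED\Bigl(\bigl(X^{(j-1)},\widehat X\bigr),\bigl(Y^{(j-1)},Y^{(j)}\bigr)\Bigr)\leq k,
  \label{eq:test}
\end{equation}
where a pair of tracks is read as one word over the product alphabet. After stage $M$, the decoder outputs the recovered message segments.

\section{Correctness and Rate Analysis}
\label{sec:analysis}

The analysis has four parts. We first construct Hamming-metric codes in which every codeword has only short self-matchings. We then show that one of the partial words formed at each stage has a high score, which proves Theorem~\ref{thm:tracks}. Next we build a sketch that replaces the fixed pilot when $\delta$ is small. Finally, we choose the parameters and compare the result with the converse.

\subsection{Component Codes}

We use the following facts about the Garcia--Stichtenoth tower~\cite{gs}. Let $r\geq8$ be a power of two, let $F_1=\F_{r^2}(x_1)$, and let $F_i=F_{i-1}(x_i)$, where
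\[
  x_i^r+x_i=\frac{x_{i-1}^r}{x_{i-1}^{r-1}+1}.
\]
The field $F_i$ has degree $r^{i-1}$ over $F_1$ and genus at most $r^i$. The pole of $x_1$ is totally ramified; call the place above it $P_\infty$. The $r^2-r$ places $x_1=\alpha$ with $\alpha^r+\alpha\neq0$ split completely, giving $(r-1)r^i$ rational places. Generator matrices for the evaluations of the spaces $\mathcal L(mP_\infty)$ at these places can be computed deterministically in time polynomial in the code length~\cite{shum}. Passing to intermediate fields gives codes of every length.

\begin{lemma}[Algebraic-geometry codes]
\label{lem:ag}
Let $r\geq8$ be a power of two and let $n\geq r^2$. In polynomial time, one can construct an integer $g\leq4n/r$ and linear codes $\calA_0\subseteq\cdots\subseteq\calA_{n-1}\subseteq\F_{r^2}^n$ such that:
\begin{enumerate}
\item[(i)] $m+1-g\leq\dim\calA_m\leq m+1$, and a nonzero word of $\calA_m$ has at most $m$ zeros;
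\item[(ii)] the projection of $\calA_m$ to any set of at most $m+1-2g$ coordinates is onto;
\item[(iii)] a word of $\calA_m$ can be recovered in polynomial time from any partial word whose score against it exceeds $m+g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be the least power of two with $(r-1)g\geq n$, so that $r<g\leq4n/r$. Choose $i\geq2$ with $r^{i-1}<g\leq r^i$. The maps $x_i\mapsto x_i+\beta$, for $\beta\in\F_r$, form the Galois group of $F_i/F_{i-1}$. Take a subgroup $\Gamma$ of order $r^i/g$, and let $F'$ be its fixed field. By the Hurwitz formula, the genus of $F'$ is at most $1+(r^i-1)/|\Gamma|<g+1$, and hence at most $g$. The split places lie over $(r-1)g\geq n$ rational places of $F'$. Let $P'$ be the place of $F'$ below $P_\infty$, and let $\calA_m$ be the evaluation of $\mathcal L(mP')$ at $n$ of these places. Parts (i) and (ii) follow from the Riemann--Roch theorem.

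The space $\mathcal L(mP')$ consists of the $\Gamma$-invariant functions in $\mathcal L(m|\Gamma|P_\infty)$. Since $m|\Gamma|<(r-1)r^i$, a function in the latter space is invariant exactly when its evaluation vector is constant on $\Gamma$-orbits. Thus $\calA_m$ is obtained by linear algebra from a code on $F_i$ of length at most $r^2g=n^{O(1)}$.

Part (iii) is the basic decoding algorithm~\cite{sv}, which we recall. Let the partial word $w$ have $N$ unerased coordinates, and put $u=\floor{(N-m-g-1)/2}$. It disagrees with the codeword $x$ in at most $u$ of them. Solve the linear system $f'_p=f_pw_p$, over all unerased $p$, for a nonzero $f\in\calA_{u+g}$ and an $f'\in\calA_{u+g+m}$. A solution exists because some nonzero $f$ vanishes at all the errors. For any solution, the word $(f'_p-f_px_p)_p$ lies in $\calA_{u+g+m}$ and has at least $N-u>u+g+m$ zeros, so it is zero. This reveals $x$ on at least $n-u-g>m$ coordinates, which determine it.
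\end{proof}

A \textit{pattern} of size $t$ is a sequence of pairs $(i_a,j_a)\in[n]^2$, $a\in[t]$, strictly increasing in both coordinates, with $i_a\neq j_a$. A word \textit{realizes} the pattern if the pattern is one of its self-matchings. The indices $\max\{i_a,j_a\}$ are strictly increasing, so each required equality involves a new coordinate. Consequently, if the coordinates involved are independent and uniform on $Q$ letters, then
\begin{equation}
  \Pr\{\text{the pattern is realized}\}=Q^{-t}.
  \label{eq:pattern}
\end{equation}
The next lemma is a standard consequence; compare~\cite{hs,chlsw}.

\begin{lemma}[Pilot word]
\label{lem:pilot}
For every integer $c\geq1$, a word $x$ of length $n$ over $2^c$ letters with $\sm(x)\leq3\cdot2^{-c/2}n$ can be computed in polynomial time. The one-word code $\{x\}$ is $8c2^{-c/2}$-locating.
\end{lemma}

\begin{proof}
Let $t=\floor{3\cdot2^{-c/2}n}+1$. By~\eqref{eq:pattern}, a uniform word realizes on average at most $(en/t)^{2t}2^{-ct}<1$ patterns of size $t$. Fix the symbols from left to right without increasing this expectation. Once a prefix is fixed, the conditional probability of a pattern is a product over its pairs. A pair inside the prefix contributes $0$ or $1$, and any other pair contributes $2^{-c}$. The sum over all patterns is therefore computable by dynamic programming. For the last claim, take $\tau=0$ and $s=c$ in~\eqref{eq:locating}.
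\end{proof}

For payload tracks, the shift must work for every message, so we let it depend on the message. We draw it from a subcode, which means that the decoder does not need to be told its value.

\begin{lemma}[Payload codes]
\label{lem:payload}
Fix an even $c\geq16$. For all large $n$ and every integer $a\leq n$, there is a code in $\F_{2^c}^n$ with at least $a-17\cdot2^{-c/2}n$ message symbols and a polynomial-time encoder such that:
\begin{enumerate}
\item[(i)] distinct codewords agree in fewer than $a$ coordinates;
\item[(ii)] the message can be recovered in polynomial time from any partial word of score at least $a$;
\item[(iii)] every codeword $x$ has $\sm(x)\leq9\cdot2^{-c/4}n$, and the code is $19c2^{-c/4}$-locating.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=2^c$ and $r=2^{c/2}$. If $a\leq17n/r$, use the single word of Lemma~\ref{lem:pilot}. Otherwise, apply Lemma~\ref{lem:ag} and set
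\[
  t=\floor{(4\log n)/c}+1,\qquad m=a-g-1,\qquad m'=2g+2t.
\]
For large $n$ we have $m'\leq m$. The message space is a fixed complement of $\calA_{m'}$ in $\calA_m$. Its dimension is at least $a-4g-2t-1\geq a-17n/r$. A message $u$ is encoded as $u+z$ for a shift $z\in\calA_{m'}$ chosen below. Parts (i) and (ii) hold for any choice of shifts, since the decoder recovers $u+z$ and reduces it modulo $\calA_{m'}$.

Let $W=\floor{tQ^{1/4}/3}$. Call a pattern of size $t$ \textit{short} if $i_t-i_1<W$ and $j_t-j_1<W$. The number of short patterns is at most
\[
  n^2\binom Wt^2\leq n^2Q^{t/2}\leq n^4\sqrt Q.
\]
For uniform $z\in\calA_{m'}$, any $2t$ coordinates of $u+z$ are independent and uniform by Lemma~\ref{lem:ag}(ii). The expected number of realized short patterns is therefore at most $n^2Q^{-t/2}<1$. Each pattern is an affine condition on the coefficients of $z$ in a basis, so Gaussian elimination gives its probability after some coefficients are fixed. The method of conditional expectations now finds, in polynomial time, a shift for which no short pattern is realized.

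Split any self-matching of $u+z$ into consecutive groups of $t$ pairs, with fewer than $t$ pairs left over. Each group spans at least $W$ positions in one of the two coordinates, so there are at most $2n/W$ groups. Hence $\sm(u+z)\leq2nt/W+t\leq9Q^{-1/4}n$ for large $n$. Taking $\tau=0$ and $s=c$ in~\eqref{eq:locating} completes (iii).
\end{proof}

\subsection{Positioning from the preceding track}

An inserted symbol can compete with a transmitted one for the same position, so a single matching is not enough. Each further matching may misplace up to $\mu$ transmitted symbols. The next lemma shows that a good stopping point comes early.

\begin{lemma}[Early stopping]
\label{lem:score}
Suppose that $\ED(X,Y)\leq k$ and that $X^{(j-1)}$ has been recovered. Then, at stage $j$, one of $w^{(0)},\ldots,w^{(s)}$ has score at least $n-k-\eta_{j-1}n$ against $X^{(j)}$.
\end{lemma}

\begin{proof}
Take a largest matching between $X$ and $Y$, and discard the pairs whose first coordinate exceeds $n-\tau$. By~\eqref{eq:ed}, the remaining matching $\calM^\star$ satisfies
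\begin{equation}
  2|\calM^\star|-|Y|\geq n-k-2\tau.
  \label{eq:true-matching}
\end{equation}
Write $\mathcal P_h=\calM_1\cup\cdots\cup\calM_h$. Let $N_h=|Y|-|\mathcal P_h|$ be the number of received positions not used by $\mathcal P_h$, and let $N_h^\star$ be the number of these that are used by $\calM^\star$.

Consider the received positions that are used by both $\calM^\star$ and $\calM_h$, but with different partners. The pairs of partners form a self-matching of the reference, so there are at most $\mu$ such positions. Therefore,
\begin{equation}
  |\mathcal P_h\cap\calM^\star|\geq|\calM^\star|-N_h^\star-h\mu.
  \label{eq:correct-pairs}
\end{equation}

Suppose that coordinate $i$ occurs in $u\in\{0,1\}$ pairs of $\mathcal P_h\cap\calM^\star$ and in $u'$ other pairs of $\mathcal P_h$. It contributes $1$ to the score if $(u,u')=(1,0)$, at least $-1$ if $(u,u')=(0,1)$, and $0$ otherwise. In every case it contributes at least $u-u'$. By~\eqref{eq:true-matching} and~\eqref{eq:correct-pairs}, the score of $w^{(h)}$ is at least
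\begin{equation}
  2|\mathcal P_h\cap\calM^\star|-|\mathcal P_h|
  \geq n-k-2\tau-2h\mu-(2N_h^\star-N_h).
  \label{eq:score}
\end{equation}

If $2N_h^\star\leq N_h$ for some $h<s$, the claim follows from~\eqref{eq:score} and~\eqref{eq:locating}. Otherwise, maximality gives $|\calM_{h+1}|\geq N_h^\star>N_h/2$ for every $h<s$. Then
\[
  2N_s^\star-N_s\leq N_s\leq2^{-s}|Y|\leq2^{1-s}n,
\]
and the claim follows with $h=s$.
\end{proof}

\subsection{Proof of the track theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tracks}]
Restricting to a set of tracks does not increase edit distance, so track $0$ is decoded correctly. Assume that track $j-1$ is correct. By Lemmas~\ref{lem:score} and~\ref{lem:payload}(ii), the word $X^{(j)}$ is among the candidates at stage $j$, and it passes~\eqref{eq:test}.

Suppose that a different $\widehat X\in\calC_j$ also passes. The words $(X^{(j-1)},X^{(j)})$ and $(X^{(j-1)},\widehat X)$ are then within edit distance $2k$, so they have a matching of size at least $n-k$. Fewer than $a_j$ of its pairs have the form $(i,i)$, by Lemma~\ref{lem:payload}(i). The others form a self-matching of $X^{(j-1)}$, so they number at most $\mu+2\tau\leq\eta_{j-1}n$. This contradicts~\eqref{eq:thresholds}. By induction, all tracks are recovered, and every step takes polynomial time.

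Since $n-k\geq\rho n$, track $j\geq1$ carries at least
\[
  c_j\bigl(\rho-\eta_{j-1}-18\cdot2^{-c_j/2}\bigr)n
\]
bits for large $n$. By~\eqref{eq:widths}, we have $c_1<3c$ and $c_{j+1}<6c_j$ for $j\geq1$. Hence
\[
  \Delta\leq\Delta_0+3\eta c
  +114\sum_{j=1}^{M-1}c_j^22^{-c_j/4}
  +18\sum_{j=1}^Mc_j2^{-c_j/2}.
\]
The widths are at least $c\geq16$ and at least double at each step. Each term is therefore at most a quarter of the preceding one, and both sums are $O(c^22^{-c/4})$.
\end{proof}

\subsection{A sketch for the low-noise bootstrap}

A fixed pilot costs at least $\rho$ bits per symbol, which is much more than $H(\delta)$ when $\delta$ is small. In that regime the bootstrap must itself consist almost entirely of data. We protect it with a sketch, which uses successive revelation a second time. Here the revealed tracks are samples of doubling density, and they are recovered only approximately.

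For a word $z$ over $[Q]$, put $z_0=0$. Let $v(z)$ be the set of pairs that occur an odd number of times among $(z_{i-1},z_i)$, $1\leq i\leq|z|$. Then
\begin{equation}
  |v(z)|\leq|z|,\qquad|v(z)\oplus v(z')|\leq3\,\ED(z,z').
  \label{eq:lipschitz}
\end{equation}
If the symbols of $z$ are distinct, one reads $z$ from $v(z)$ by following the pairs from $0$.

\begin{lemma}[Sketching adjacent pairs]
\label{lem:sketch}
For $0<\gamma\leq1/2$, there is an integer $B$ with $1/\gamma\leq B\leq\gamma^{-O(1)}$ such that the following holds for every $Q\geq2$ and all large $n$. Cut $x\in[Q]^n$ into consecutive blocks of length $B$, the last possibly shorter. There is a sketch of $x$ with $O(\gamma n\log(Q/\gamma))$ bits which, together with any $y$ satisfying $\ED(x,y)\leq\gamma n$, determines $v(z)$ for every block $z$. Sketching and recovery take deterministic polynomial time.
\end{lemma}

\begin{proof}
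\textit{Step 1: parameters.}
For every perfect square $b$, the Margulis--Gabber--Galil graph is given by eight explicit permutations of $[b]$. The average of their matrices is symmetric and has norm at most $5\sqrt2/8$ on vectors of sum zero~\cite[Theorem~8.2]{hlw}. Taking all products of a suitable length $O(\log(1/\gamma))$ gives permutations $\varphi_1,\ldots,\varphi_D$, with $D\leq\gamma^{-O(1)}$ independent of $b$, whose average $P$ satisfies
\begin{equation}
  \|Pf\|_2^2\leq\frac{\|f\|_1^2}{b}+\gamma\|f\|_2^2,
  \qquad f\in\mathbb R^b.
  \label{eq:expander}
\end{equation}
Set
\[
  B=\ceil{(50D^2/\gamma)^2},\qquad t=\ceil{\log n/\log B},\qquad L=tB,
\]
\[
  \ell=25\log n,\qquad G=\ceil{2^{26}\gamma L},\qquad\kappa=6\gamma n.
\]
Let $b$ be the least perfect square with $bL\geq n$. For large $n$ we have $b\leq2n/L$, and hence
\begin{equation}
  bD^2\ell\leq\frac{50D^2n\log B}{B}\leq\gamma n,
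  \qquad
  2^{26}\gamma n\leq bG=O(\gamma n).
  \label{eq:parameters}
\end{equation}

\textit{Step 2: parsings.}
A \textit{frame} of a word is a substring of length at most $L$, cut into $t$ possibly empty pieces. Its vector is the concatenation of the vectors $v$ of its pieces. This is a subset of $[U]$, where $U=tQ(Q+1)$, of size at most $L$. A word of length at most $2n$ has at most
\[
  (2n+1)\binom{L+t}{t}\leq(2n+1)B^{2t}\leq n^4
\]
frames. A \textit{parsing} $\pi$ is a sequence of $b$ nonoverlapping frames, ordered from left to right. Their vectors are the rows of a set $V(\pi)\subseteq[b]\times[U]$. The blocks of $x$, followed by empty pieces, form a parsing of $x$. Let $A$ be its set; this is what we must recover.

We claim that for every parsing $\pi$ of one of $x,y$, there is a parsing $\sigma$ of the other with
\begin{equation}
  |V(\pi)\oplus V(\sigma)|\leq\kappa.
  \label{eq:transfer}
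\end{equation}
To see this, move all cuts across a fixed optimal alignment. The edit distances between corresponding pieces sum to at most $\gamma n$. If the image of a frame is longer than $L$, its excess length is at most the sum of these distances within that frame. Truncating such images to length $L$ therefore at most doubles the total, and~\eqref{eq:lipschitz} gives~\eqref{eq:transfer}. In particular, $y$ has a parsing $\pi^\star$ with $|A\oplus V(\pi^\star)|\leq\kappa$.

\textit{Step 3: samples and buckets.}
Let $\calF$ consist of all sets $(f_0\oplus f_1)\cup(f_0\oplus f_2)$, where $f_0,f_1,f_2$ are vectors of frames of $x$. There are at most $n^{12}$ such sets, each of size at most $3L$.

Fix $p=2^{-j}$ with $j\geq1$. We assign to some elements $u\in[U]$ a \textit{class} $d(u)\in[D]$ and a \textit{cell} $\zeta(u)\in[G]$. Let $n_d(F)$ be the number of elements of $F$ of class $d$. Let $Z_{d,d'}(F,F')$ be the number of $u\in F$ of class $d$ that have the same cell as some $u'<u$ in $F'$ of class $d'$. We require, for all $F,F'\in\calF$ and $d,d'\in[D]$,
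\begin{gather}
  n_d(F)\leq\frac{2p|F|}{D}+\ell,
  \qquad
  \sum_{d=1}^Dn_d(F)\geq\frac{p|F|}{2}-\ell,
  \label{eq:classes}\\
  Z_{d,d'}(F,F')\leq\frac{2n_d(F)n_{d'}(F')}{G}+\ell.
  \label{eq:cells}
\end{gather}

Such an assignment is found with pessimistic estimators~\cite{rag}. Consider a sequence of random choices and at most $2^\ell$ counters, each of which starts at zero and grows by $0$ or $1$ at each step. A counter $Z$ that grows at step $u$ with conditional probability at most $p_u$ may be given the potential $2^Z/\prod(1+p_u)$. If the probability is exactly $p_u$, it may instead be given the potential $2^{-Z}/\prod(1-p_u/2)$. The products run over the completed steps. The sum of the potentials starts at no more than $2^\ell$ and does not increase in expectation, so at each step we can pick an outcome that does not increase it. At the end, counters of the first kind satisfy $Z\leq2\sum p_u+\ell$, and those of the second kind satisfy $Z\geq\frac12\sum p_u-\ell$.

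Apply this first to the process that gives each $u$ each class with probability $p/D$, and no class with probability $1-p$. This yields~\eqref{eq:classes}. Then apply it to the process that chooses uniform cells in increasing order of $u$. The counter $Z_{d,d'}(F,F')$ can grow at only $n_d(F)$ steps, each time with probability at most $n_{d'}(F')/G$. This yields~\eqref{eq:cells}. Each process has at most $n^{25}=2^\ell$ counters, so the time is polynomial.

The \textit{sample} $S$ consists of all $(i,u)\in[b]\times[U]$ for which $u$ has a class. The \textit{bucket} of such an element is
\[
  \bigl(\varphi_{d(u)}(i),\zeta(u)\bigr)\in[b]\times[G].
\]
For $T\subseteq[b]\times[U]$, let $\col(T)$ be $|T\cap S|$ minus the number of buckets occupied by $T\cap S$. Adding an element to $T$ increases $\col(T)$ by $0$ or $1$. At most $2\col(T)$ elements of $T\cap S$ share their bucket with another such element. We claim that
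\begin{equation}
  \col(T)\leq\kappa
  \quad\text{if every row $T_i$ lies in $\calF$ and }p|T|\leq320\kappa.
  \label{eq:collisions}
\end{equation}

Elements of one bucket have distinct second coordinates, because each $\varphi_d$ is a permutation. Thus $\col(T)$ counts the elements of $T\cap S$ that share a bucket with one of smaller second coordinate. Put $f_i=|T_i|$ and, for $w\in[b]$,
\[
  N_w\triangleq\sum_dn_d\bigl(T_{\varphi_d^{-1}(w)}\bigr)\leq2p(Pf)_w+D\ell.
\]
Using~\eqref{eq:cells}, then~\eqref{eq:expander} and $\|f\|_2^2\leq3L|T|$, we obtain
\begin{align*}
  \col(T)
  &\leq\sum_w\sum_{d,d'}Z_{d,d'}\bigl(T_{\varphi_d^{-1}(w)},T_{\varphi_{d'}^{-1}(w)}\bigr)
  \leq\frac2G\sum_wN_w^2+bD^2\ell\\
  &\leq\frac{16p^2|T|^2}{bG}+\frac{48\gamma Lp^2|T|}{G}+\frac{4bD^2\ell^2}{G}+bD^2\ell.
\end{align*}
We have $p|T|\leq2^{11}\gamma n$, and both $\gamma L/G$ and $\ell/G$ are at most $2^{-26}$. By~\eqref{eq:parameters}, each of the four terms is at most $\gamma n$. This proves~\eqref{eq:collisions}.

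\textit{Step 4: successive refinement.}
Let $J=\ceil{\log(1/\gamma)}$. For each $j\in[J]$, the sketch contains the assignment for $p=2^{-j}$ and, for each bucket, the parity of the number of elements of $A\cap S$ in it. The assignments take $o(n)$ bits, and the parities take $JbG=O(\gamma n\log(1/\gamma))$ bits.

Put $E_j=64\kappa2^j$. For $j=J,\ldots,1$, the decoder starts with a parsing $\pi$ of $y$ whose error set $I=A\oplus V(\pi)$ has size at most $E_j$, and it finds one whose error set has size at most $E_{j-1}$. Initially all frames are empty, which suffices because $|A|\leq n\leq E_J$.

From the sketch and $V(\pi)$, the decoder computes the bucket parities of $I\cap S$. It defines a binary vector $\widetilde A$ on $S$ by adding to each coordinate of $V(\pi)$ the parity of its bucket. Let $\Xi\subseteq S$ be the set on which $\widetilde A$ differs from $A$. An element belongs to $\Xi$ only if its bucket contains a different element of $I\cap S$.

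The decoder now chooses a parsing $\pi'$ of $y$ that minimizes the Hamming distance between $V(\pi')$ and $\widetilde A$ on $S$, subject to
\[
  |V(\pi')\oplus V(\pi)|\leq2E_j.
\]
The objective and the constraint are sums over frames. Dynamic programming over the frame number, the end position, and the accumulated constraint value therefore solves this problem in polynomial time.

Let $I'=A\oplus V(\pi')$, so that $|I'|\leq3E_j$. The objective at $\pi'$ equals $|\Xi|+|I'\cap S|-2|I'\cap\Xi|$. The parsing $\pi^\star$ is feasible, and its objective is at most $|\Xi|+\kappa$. Hence
\begin{equation}
  |I'\cap S|\leq\kappa+2|I'\cap\Xi|\leq\kappa+4\col(I\cup I').
  \label{eq:sample-error}
\end{equation}
By~\eqref{eq:transfer}, there are parsings $\sigma,\sigma'$ of $x$ for which $I_0=A\oplus V(\sigma)$ and $I_0'=A\oplus V(\sigma')$ are within distance $\kappa$ of $I$ and $I'$, respectively. The set $T=I_0\cup I_0'$ has all its rows in $\calF$, and $|T|\leq4E_j+2\kappa\leq5E_j$. Since $pE_j=64\kappa$, the claim~\eqref{eq:collisions} applies and gives $\col(I\cup I')\leq3\kappa$. Then~\eqref{eq:sample-error} gives $|I_0'\cap S|\leq14\kappa$. The rows of $I_0'$ also lie in $\calF$, so~\eqref{eq:classes} yields
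\[
  \tfrac12p|I_0'|\leq14\kappa+b\ell\leq15\kappa.
\]
Thus $p|I'|\leq31\kappa$, and $|I'|\leq E_{j-1}$ as required.

\textit{Step 5: exact recovery.}
The decoder now holds a vector within Hamming distance $E=\ceil{64\kappa}$ of $A$. Its length is $N=bU\leq nQ^2$. Let $r$ be the least power of two with $r\geq\max\{8,Q^2/\gamma\}$, and apply Lemma~\ref{lem:ag} at length $N$, so that $g\leq4\gamma n$. Put $m=N-2E-g-1$. If $m<0$, then $N=O(\gamma n)$, and the sketch contains $A$ itself. Otherwise, it contains the syndrome of $A\in\F_{r^2}^N$ with respect to $\calA_m$. This takes at most $2E+2g$ field elements, or $O(\gamma n\log(Q/\gamma))$ bits. The decoder subtracts from its estimate any vector with this syndrome. The result has score at least $N-2E>m+g$ against the corresponding word of $\calA_m$, so Lemma~\ref{lem:ag}(iii) recovers $A$.
\end{proof}

\subsection{Proof of bounded defect}

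\begin{proof}[Proof of Theorem~\ref{thm:defect}]
For part (a), let $c_0$ be the least even integer with $c_0\geq2\lambda+4\log\lambda$, and let $c=16\ceil\lambda$. The bootstrap is the one-word code of Lemma~\ref{lem:pilot}, for which
\[
  \Delta_0=\rho c_0,\qquad\eta=8c_02^{-c_0/2}=O(\rho/\lambda).
\]
Both $\eta c$ and $c^22^{-c/4}$ are $O(\rho)$, and $c_0+c=O(\lambda)$. Theorem~\ref{thm:tracks} gives the stated bound. The two remarks on its size follow from $\rho\lambda=O(1)$ and $H(\delta)=\rho\log(1/\rho)+O(\rho)$.

For part (b), let $\delta_0>0$ be a sufficiently small absolute constant. If $\delta\geq\delta_0$, then $\rho\lambda=O(H(\delta))$ and $\lambda\leq2\log(1/\theta)$, so part (a) suffices. Assume that $\delta<\delta_0$, and put $\Lambda=\log(1/\delta)$. Take $B$ from Lemma~\ref{lem:sketch} with $\gamma=4\delta$, and let $c_0$ be the least even integer such that
\[
  9\cdot2^{-c_0/4}\leq\delta^2/B.
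\]
Then $8\Lambda\leq c_0=O(\Lambda)$. A bootstrap codeword consists of a \textit{body} of length $n_1=n-\tau\geq n/2$ followed by a \textit{trailer} of length $\tau$, which is fixed below.

The body $x$ encodes the message by Lemma~\ref{lem:payload}, with width $c_0$, length $n_1$, and threshold $a=n_1$. It carries at least $(1-\delta)c_0n_1$ bits, and
\[
  \sm(x)\leq\mu\triangleq\delta^2n/B.
\]
At most $\mu$ of its length-$B$ blocks contain a repeated symbol, because one repeated pair from each such block gives a self-matching. Form a string consisting of the sketch of $x$ from Lemma~\ref{lem:sketch}, one bit per block marking those with a repeated symbol, and the contents of the marked blocks. Its length is at most $C_1\delta\Lambda n$, for an absolute constant $C_1\geq4$ that does not depend on $\tau$.

Set $\tau=\ceil{C_1\delta n}$, which is at most $n/2$ for small $\delta_0$. The trailer encodes this string, padded with zeros, by the code of part (a) with error fraction $1/2$, alphabet size $2^{c_0}$, and length $\tau$. For small $\delta_0$, that code exists and carries $(c_0/2-O(1))\tau\geq\Lambda\tau$ bits, which is enough. It corrects $\floor{\tau/2}\geq2k$ edits.

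To decode, cut the received track after $n_1$ symbols. An optimal alignment supplies a cut whose two sides are at distances $k_1$ and $k_2$ from the body and the trailer, with $k_1+k_2\leq k$. Our cut is within $k_1$ positions of that one, so each side is within distance $2k$ of its original. The trailer is therefore decoded correctly. Since $2k\leq\gamma n_1$, Lemma~\ref{lem:sketch} gives $v(z)$ for every block $z$ of the body. This determines the unmarked blocks, and the marked blocks are given in the trailer. Thus the body and its message are recovered.

This bootstrap has defect $\Delta_0=O(\delta c_0)=O(\delta\Lambda)$. With the values of $\tau$ and $\mu$ above and $s=\ceil\Lambda$, it is $O(\delta)$-locating. Apply Theorem~\ref{thm:tracks} with $c=16\ceil\Lambda$. We have $c_0+c=O(\Lambda)$, and the resulting defect is $O(\delta\Lambda)=O(H(\delta))$.
\end{proof}

\subsection{Proof of optimal symbol length}

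\begin{proof}[Proof of Theorem~\ref{thm:alphabet}]
A code of defect $\Delta$ has rate at least $1-\delta-\eps$ exactly when $\Delta\leq\eps\log q$. For every power of four, defect $O(1)$ is achievable. Indeed, Theorem~\ref{thm:defect}(a) applies if $\log q\geq C\lambda$, and otherwise a one-word code has defect $\rho\log q=O(1)$. This proves the first claim. If $\eps\leq\theta/2$, let $\log q$ be the least even integer that is at least $CH(\delta)/\eps$. Since $H(\delta)/\eps\geq2\log(1/\theta)$, Theorem~\ref{thm:defect}(b) applies and proves the second claim.

For the converse, suppose that $q$-ary $\delta$-codes $\calC$ of rate at least $\rho-\eps>0$ exist for infinitely many $n$. Distinct codewords have no common subsequence of length $n-k$.

First let $\delta\leq3/4$. Following~\cite{kk}, give a word of length $u$ with $h$ runs the weight $1/h$. The total weight of all words of length $u$ is
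\[
  \sum_{h=1}^u\frac1h\binom{u-1}{h-1}q(q-1)^{h-1}
  =\frac{q(q^u-1)}{u(q-1)}\leq\frac{2q^u}{u}.
\]
A word of length $u+1$ with $h$ runs has $h$ distinct subsequences of length $u$, each with at most $h$ runs. Their total weight is at least one.

Put $k'=\min\{k,\floor{(n-k)/u}\}$. Weight a word of length $n-k$ by the product of the weights of its first $k'$ blocks of length $u$. From a codeword, delete one symbol in each of the first $k'$ blocks of length $u+1$, and delete the last $k-k'$ symbols. The words obtainable in this way have total weight at least one, and these sets of words are disjoint for distinct codewords. Hence $|\calC|\leq q^{n-k}(2/u)^{k'}$. Letting $n\to\infty$ gives
\[
  \eps\log q\geq\min\{\delta,\rho/u\}\log(u/2).
\]
Take $u=\floor{\rho/\delta}$ if $\delta\leq1/5$, and $u=4$ otherwise. In both cases the right-hand side is $\Omega(H(\delta))$.

Now let $\delta>3/4$. As in~\cite{hss}, the $\ceil{\rho q}$ most frequent letters of a codeword occupy at least $\ceil{\rho n}=n-k$ positions. Each codeword thus has a subsequence of length $n-k$ that uses only these letters, and
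\[
  |\calC|\leq2^q\ceil{\rho q}^{\,n-k}.
\]
Positive rate forces $\rho q>1$, so $\ceil{\rho q}\leq2\rho q$. It follows that $\eps\log q\geq\rho\log(1/(2\rho))=\Omega(H(\delta))$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Efficient insertion--deletion codes need not pay for a synchronization string whose accuracy matches their gap to the Singleton bound. A coarse bootstrap is enough, because tracks of doubling width supply the remaining accuracy while carrying data. This gives a loss of $O(H(\delta))$ bits per symbol, and shows that symbols of $\Theta(H(\delta)/\eps)$ bits are necessary and sufficient for polynomial-time codes of rate $1-\delta-\eps$ when $\eps\leq\theta/2$. We have not determined the optimal constant in this expression. Our algorithms also have a large polynomial exponent, and we leave open whether the same symbol length is possible in near-linear time.

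\end{document}
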